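\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbf F}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\title{Sharp $\ell^p$-Boundedness for Integral Maximal Functions\\ on Hypersurfaces and Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the range of $\ell^p(\Z^d)$-boundedness of Magyar's maximal function for every nonsingular integral form of degree $k\ge3$ in $d>k2^k$ variables. It is bounded exactly when $p>d/(d-k)$, and it is of weak type at the critical exponent. This proves a conjecture of Cook and Hughes for nonsingular forms; an example shows that the singular locus must be restricted. The same result holds, with $k$ replaced by the sum of the degrees, for every smooth complete intersection in sufficiently many variables. As an application, we obtain the sharp range for the maximal function over the prime points of such varieties.
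\end{abstract}

\section{Introduction}

This paper concerns maximal averages over the integer solutions of Diophantine equations in many variables. Let $\F=(F_1,\dots,F_R)$ be a system of forms in $d$ variables, with integer coefficients and degrees $k_1,\dots,k_R\ge2$. Put
\[ k:=\max_i k_i,\qquad K:=k_1+\dots+k_R, \]
and assume that $d>K$. Write $|y|$ for the sup-norm of a vector $y$. One expects the equation $\F(y)=\lambda$ to have at most about $N^{d-K}$ integer solutions with $|y|\le N$. For $f:\Z^d\to\mathbb C$, we therefore define
\begin{equation}\label{defA}
A_Nf(x):=N^{K-d}\sup_{\lambda\in\Z^R}\sum_{\substack{|y|\le N\\ \F(y)=\lambda}}|f(x-y)|,\qquad A_*f:=\sup_{N\ge1}A_Nf.
\end{equation}
If $f$ is the unit mass at the origin, then $A_*f(x)=|x|^{K-d}$ for $x\neq0$. Hence $A_*$ can be bounded on $\ell^p(\Z^d)$ only when $p$ exceeds
\[ p_c:=\frac d{d-K}. \]
Let $\sigma$ be the dimension of the variety
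\[ V^*:=\big\{x\in\mathbb C^d:\operatorname{rank}(\partial F_i/\partial x_l)<R\big\}, \]
and let $B:=d-\sigma$ be the \emph{Birch rank} of $\F$. A single form is \emph{nonsingular} when $\sigma=0$.

We write $X\lesssim Y$ when $|X|\le CY$ for a constant $C$ that may depend on $\F$ and on fixed parameters, such as Lebesgue exponents. The exponent conjugate to $p$ is $p'$. We put $e(z)=e^{2\pi iz}$, and $\|x\|$ is the distance from a real vector $x$ to the nearest integer vector.

When $R=1$ and $B>(k-1)2^k$, the work of Birch \cite{Birch} and Magyar \cite{Magyar} shows that, for a positive definite form $F$, the number of solutions of $F(y)=\lambda$ has order $\lambda^{d/k-1}$ for all $\lambda$ in an infinite arithmetic progression $\Gamma$. The \emph{Birch--Magyar maximal function} is the supremum over $\lambda\in\Gamma$ of the averages over these solutions. For indefinite forms one inserts a cutoff at scale $\lambda^{1/k}$ (see \cite{CH}). In either case the maximal function is majorized by a constant multiple of $A_*$, and it too is unbounded for $p\le p_c$.

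For the sum of $d\ge5$ squares, Magyar, Stein and Wainger \cite{MSW} proved boundedness for all $p>p_c$, and Ionescu \cite{Ionescu} proved a restricted weak-type bound at $p_c$. For general forms with $B>(k-1)2^k$, Magyar \cite{Magyar} proved boundedness on $\ell^2$. Hughes \cite{HughesImp} extended this to the range
\begin{equation}\label{old}
p'<2+\frac1{3k}\Big(\frac B{(k-1)2^k}-1\Big),
\end{equation}
which is the best that we know of in the literature (see the account in \cite{BCSS}). For $k$-spheres, Anderson, Cook, Hughes and Kumchev \cite{ACHK} improved on \cite{MagyarDyadic,HughesWaring} and obtained a larger range in dimensions $d\gtrsim k^2$, which also stops short of $p_c$. Cook and Hughes \cite[Conjecture 1]{CH} conjectured that the Birch--Magyar maximal function is bounded for all $p>p_c$ once $d$ is large in terms of $k$; see also \cite{Cook}. Our first theorem proves this for all nonsingular forms, and includes the endpoint.

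\begin{thm}\label{thm1}
If $F$ is a nonsingular form of degree $k\ge3$ in $d>k2^k$ variables, then
\begin{equation}\label{weak}
\#\{x\in\Z^d:A_*f(x)>t\}\lesssim t^{-p_c}\|f\|_{p_c}^{p_c}\qquad(t>0).
\end{equation}
Moreover, $A_*$ is bounded on $\ell^p(\Z^d)$ if and only if $p>p_c=d/(d-k)$.
\end{thm}

The dimension required here exceeds that in Magyar's $\ell^2$ theorem only by the factor $k/(k-1)$. Table~\ref{table} compares the exponents.

\begin{table}[!htb]
\centering
\begin{tabular}{lcccccc}
\toprule
$(k,d)$ & $(3,25)$ & $(3,100)$ & $(3,1000)$ & $(4,65)$ & $(4,100)$ & $(4,1000)$\\
\midrule
Range \eqref{old} & 1.941 & 1.632 & 1.128 & 1.971 & 1.917 & 1.377\\
Theorem \ref{thm1} & 1.136 & 1.031 & 1.003 & 1.066 & 1.042 & 1.004\\
\bottomrule
\end{tabular}
\caption{The lower end of the range of $p$ for a general nonsingular form, to three decimals.}\label{table}
\end{table}

Our second theorem treats systems of arbitrary degrees and allows singularities. Earlier work in higher codimension has dealt with particular quadratic systems; see Anderson, Kumchev and Palsson \cite{AKP}. A \emph{period} of $\F$ is a nonzero $h\in\Z^d$ such that $\F(x+h)=\F(x)$ identically.

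\begin{thm}\label{thm2}
If $\F$ has no period and
\begin{equation}\label{dim}
d>3K\big(\sigma+(R+2)(12kR)^{k-1}\big),
\end{equation}
then \eqref{weak} holds, and $A_*$ is bounded on $\ell^p(\Z^d)$ if and only if $p>p_c=d/(d-K)$.
\end{thm}

Suppose that $\F$ defines a smooth complete intersection, so that the cone $V^*$ meets $\{\F=0\}$ only at the origin. Then $\sigma\le R$. There is also no period, since $\F$ and its Jacobian matrix would both vanish at it. Thus Theorem~\ref{thm2} applies to every smooth complete intersection once $d$ is large in terms of the degrees.

For a single form with a large singular locus, we have the following result.

\begin{thm}\label{thm3}
If $F$ is a form of degree $k\ge3$ with $B>(k-1)2^k$, then $A_*$ is bounded on $\ell^p(\Z^d)$ whenever
\begin{equation}\label{range3}
p'<\min\big\{B/k,\ B/2-(k-2)2^{k-1}\big\}.
\end{equation}
In particular, if $B\ge k2^k$, it is bounded for all $p>B/(B-k)$.
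\end{thm}

\begin{remark}
The exponent $B/(B-k)$ is the best possible in terms of $B$, as one sees from a nonsingular form in only $B$ of the variables. Even for positive definite forms, the conjecture of \cite{CH} requires a bound on $\sigma/d$. Take
\[ F(y,z)=(y_1^2+\dots+y_v^2)^2+z_1^4+\dots+z_m^4,\qquad v>m\ge48, \]
so that $B=m+1>3\cdot2^4$. Let $f$ be the indicator of $\{|y|\le2N,\ z=0\}$. Some integer $n$ has $\gtrsim N^{v-2}$ representations as $y_1^2+\dots+y_v^2$ with $|y|\le N$. The choice $\lambda=n^2+\sum z_l^4$ then gives $A_Nf(y,z)\gtrsim N^{2-m}$ on $[-N,N]^d$. Boundedness on $\ell^p$ therefore forces $p\ge m/(m-2)>p_c$. The same test applies to the Birch--Magyar maximal function. Indeed, $\sum z_l^4$ represents every residue class to every modulus, so $\lambda\in\Gamma$ for a positive proportion of the $z$.
\end{remark}

As an application, we consider solutions in primes. Let $\mathbb P$ be the set of primes, and define
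\[ W_*f(x):=\sup_{N\ge1}\sup_{\lambda\in\Z^R}N^{K-d}\sum_{\substack{y\in\mathbb P^d,\ |y|\le N\\ \F(y)=\lambda}}(\log y_1)\cdots(\log y_d)\,|f(x-y)|. \]
For the form $x_1^k+\dots+x_d^k$, this majorizes the maximal function of the ergodic Waring--Goldbach problem, studied in \cite{ACHKprime,ACHK}.

\begin{thm}\label{thm4}
Under the hypotheses of Theorem~\ref{thm2}, $W_*$ is bounded on $\ell^p(\Z^d)$ if and only if $p>p_c$. It is not of weak type $(p_c,p_c)$.
\end{thm}

There is also an ergodic consequence. By Calder\'on's transference principle and the density of $L^2$, inequality \eqref{weak} extends the pointwise ergodic theorem of \cite{Magyar} from $L^2$ to $L^{d/(d-k)}$ for the positive forms covered by Theorem~\ref{thm1}. On the other hand, we do not obtain the sharp range when $(k-1)2^k<d<k2^k$. Nor do we make progress on the conjecture, recalled in \cite{ACHK}, that $d\gtrsim k$ variables suffice for $k$-spheres. The constant in \eqref{dim} has not been optimized.

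The arguments of \cite{HughesImp,ACHK} bound exponential sums to get an $\ell^2$ estimate, and then interpolate with $\ell^1$. To reach $p_c$ in that way one would need square-root cancellation. We avoid this by means of two observations.
\begin{itemize}
\item Weyl differencing can be applied to the $\ell^s$ operator norm of convolution with a polynomial phase. When $s'\ge2^k$, it gives the best possible bound for a typical phase, although the resulting bound for the exponential sum is no better than Birch's.
\item Since $A_N$ is positive, the equations can be replaced by congruences to large prime moduli. This removes the loss that the rational approximation of several frequencies would cause.
\end{itemize}
The first uses the $T^*T$ argument of Tomas and Stein \cite{Tomas}, together with the methods of Birch \cite{Birch} and Davenport \cite{Davenport}. The second is familiar from upper bounds for the number of rational points, as in Heath-Brown \cite{HB}.

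In Section~\ref{sec2}, we state three propositions and deduce Theorems~\ref{thm1}--\ref{thm3} from them. The propositions are proved in Sections~\ref{sec3}, \ref{sec4} and~\ref{sec5}. Section~\ref{sec6} contains the proof of Theorem~\ref{thm4}.

\section{Outline of the Proof}\label{sec2}

We may assume that $f\ge0$ and restrict $N$ in \eqref{defA} to the dyadic values $1,2,4,\dots$. From now on, all sums and suprema over $N$ or $H$ run over such values. We write $M$ for the Hardy--Littlewood maximal operator on $\Z^d$. The strong and weak $(s,s)$ norms of an operator $T$ are denoted by $\|T\|_{s\to s}$ and $\|T\|_{s\to s,\infty}$. For $s>1$ the space $\ell^{s,\infty}$ is normable, so weak-type bounds may be summed and integrated.

Any weak-type bound for $A_*$, tested on the indicator of $[-2N,2N]^d$, gives $A_N1\lesssim1$. Thus $A_*$ is then bounded on $\ell^\infty$. By interpolation, weak type $(s,s)$ implies boundedness on $\ell^p$ for all $p>s$, and so it suffices to prove weak-type bounds.

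Fix a smooth function $w\ge0$ that equals $1$ on $[-1,1]^d$ and is supported in $[-2,2]^d$. For $\theta\in\T^R$, put
\[ T_{N,\theta}f(x):=N^{-d}\sum_{y\in\Z^d}w(y/N)\,e(\theta\cdot\F(y))\,f(x-y). \]
Clearly $|T_{N,\theta}f|\lesssim Mf$. As in \cite{MagyarDyadic,MSW,ACHK}, orthogonality gives
\begin{equation}\label{circle}
A_Nf\le N^K\int_{\T^R}|T_{N,\theta}f|\,d\theta .
\end{equation}

We also use a second majorant. Let $N_0$ be large in terms of $\F$, and suppose that $N\ge N_0$ and $1\le L\le N$. For $2\le j\le k$, choose a prime $q_j$ with
\[ \tfrac12N^jL^{1-j}\le q_j\le N^jL^{1-j}, \]
and let $\Theta(N,L)\subset\T^R$ be the group of points $(a_1/q_{k_1},\dots,a_R/q_{k_R})$ with $a_i\in\Z$. Its order is at least $2^{-R}N^KL^{R-K}$. We relax each equation $F_i(y)=\lambda_i$ to a congruence modulo $q_{k_i}$, and obtain
\begin{equation}\label{cong}
A_Nf\lesssim L^{K-R}\sum_{\theta\in\Theta(N,L)}|T_{N,\theta}f|.
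\end{equation}

Define the \emph{height} of $\theta$ at scale $N$ by
\[ H_N(\theta):=\min_{u\in\mathbb N}\max\big\{u,\,N^{k_1}\|u\theta_1\|,\dots,N^{k_R}\|u\theta_R\|\big\}, \]
and put $\kappa:=(6kR)^{k-1}$. Our estimates at a single scale are as follows.

\begin{pro}\label{pro:minor}
\textup{(a)} Let $R=1$, $c\ge1$, $s'=c2^{k-1}$ and $\gamma=c/(c+k-2)$. Then
\[ \|T_{N,\theta}\|_{s\to s}\lesssim\min\{N,H_N(\theta)^\gamma\}^{-B/s'}. \]
\textup{(b)} Let $s'=2^{k-1}$, $N\ge N_0$ and $1\le L\le N$. For every nonzero $\theta\in\Theta(N,L)$,
\[ \|T_{N,\theta}\|_{s\to s}\lesssim L^{-B/s'}. \]
\textup{(c)} Let $B\ge4$. Uniformly in $\theta\in\T^R$, $\xi\in\T^d$, $a\in\Z$ and $1\le l\le d$,
\[ \sum_{y:\,y_l=a}w(y/N)\,e(\theta\cdot\F(y)+\xi\cdot y)\lesssim N^{d-1}H_N(\theta)^{-B/(2\kappa)}. \]
\end{pro}

The unit mass shows that $\|T_{N,\theta}\|_{s\to s}\gtrsim N^{-d/s'}$. Hence (a) is optimal when $\sigma=0$ and $H_N(\theta)\ge N^{1/\gamma}$. Part (c) is much cruder. Summing it over $a$ bounds the Fourier multiplier of $T_{N,\theta}$, and interpolation with $\ell^1$ then gives
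\begin{equation}\label{crude}
\|T_{N,\theta}\|_{s\to s}\lesssim H_N(\theta)^{-B/(\kappa s')}\qquad(1<s\le2).
\end{equation}

To compare different scales, we parametrize the major arcs independently of $N$. Let $\mathcal P_H$ be the set of triples $\omega=(u,b,\tau)\in\mathbb N\times\Z^R\times\mathbb R^R$ with
\[ u<2H,\qquad 0\le b_i<u,\qquad|\tau|<2H/u. \]
We equip it with counting measure in $u,b$ and Lebesgue measure in $\tau$. Its total mass is $O(H^{R+1})$. Put $\theta_N(\omega):=(b_i/u+\tau_iN^{-k_i})_{i\le R}$. Every $\theta$ with $H_N(\theta)<2H$ has this form. Hence, for $\Phi\ge0$,
\begin{equation}\label{param}
N^K\int_{H\le H_N(\theta)<2H}\Phi(\theta)\,d\theta\le\int_{\mathcal P_H}\Phi(\theta_N(\omega))\,\mathbf 1_{\{H_N(\theta_N(\omega))\ge H\}}\,d\omega .
\end{equation}
Near a fixed rational point, the supremum over all scales costs only a logarithm.

\begin{pro}\label{pro:major}
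Let $1<s\le2$, $H\ge1$ and $0<\delta\le1$. Fix $u$ and $b$, and suppose that for each $N$ in a set $\mathcal N$ of dyadic numbers we are given $\omega_N=(u,b,\tau_N)\in\mathcal P_H$ with $\|T_{N,\theta_N(\omega_N)}\|_{s\to s}\lesssim\delta$. Then
\[ \Big\|\sup_{N\in\mathcal N}|T_{N,\theta_N(\omega_N)}|\Big\|_{s\to s,\infty}\lesssim\delta\log(2H/\delta). \]
\end{pro}

Our last proposition starts from a decomposition of the type used by Bourgain \cite{Bourgain}, Ionescu \cite{Ionescu}, and Kesler, Lacey and Mena \cite{KLM} to prove restricted weak-type bounds. Combined with a count of pairs, it yields the unrestricted bound.

\begin{pro}\label{pro:end}
Suppose that $\F$ has no period. Let $p_c<s\le2$, and let $\alpha,\beta,\nu$ satisfy
\begin{equation}\label{abn}
1-\frac1{2K}<\nu<1,\qquad0\le\alpha<\nu K,\qquad\beta>\nu\Big(\frac d{s'}-K\Big).
\end{equation}
Suppose that for every real $L\ge1$ there is an operator $E_L$ with $\|E_L\|_{s\to s,\infty}\lesssim L^{-\beta}$ such that
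\begin{equation}\label{highlow}
\sup_{N\ge L}A_Nf\lesssim L^\alpha Mf+E_Lf\qquad(f\ge0).
\end{equation}
Then \eqref{weak} holds.
\end{pro}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm3}]
Let $c,s,\gamma$ be as in Proposition~\ref{pro:minor}(a). Define
\[ A_N^{\mathfrak m}f:=N^k\int_{H_N(\theta)>N^{1/\gamma}}|T_{N,\theta}f|\,d\theta,\qquad A^Hf:=\int_{\mathcal P_H}\sup_N|T_{N,\theta_N(\omega)}f|\,d\omega, \]
where the supremum is over those $N\ge H^\gamma$ for which $H_N(\theta_N(\omega))\ge H$. By \eqref{circle} and \eqref{param},
\[ A_Nf\le A_N^{\mathfrak m}f+\sum_HA^Hf. \]
We have $A^Hf\lesssim H^2Mf$, while Propositions~\ref{pro:minor}(a) and~\ref{pro:major} give
\begin{equation}\label{pieces}
\|A_N^{\mathfrak m}\|_{s\to s}\lesssim N^{k-B/s'},\qquad\|A^H\|_{s\to s,\infty}\lesssim H^{2-\gamma B/s'}\log(2H).
\end{equation}
Note that $\gamma B/s'=B/(s'+(k-2)2^{k-1})$. Both bounds are therefore summable when $s'$ is smaller than the right side of \eqref{range3}. When $B>(k-1)2^k$, that right side exceeds $2^{k-1}$, so we can take $s'$ arbitrarily close to it with $c\ge1$. This proves Theorem~\ref{thm3}.

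Now let $B=d>k2^k$. Choose $c>2$ with $s'<d/k$. Since $k\ge3$, we have $\gamma>2/k$, and so $\alpha:=2/\gamma<k$. Inequality \eqref{highlow} holds with
\[ E_L:=\sum_{H>L^{1/\gamma}}A^H+\sum_{N\ge L}A_N^{\mathfrak m}. \]
By \eqref{pieces},
\[ \|E_L\|_{s\to s,\infty}\lesssim L^{\alpha-d/s'}\log(2L)+L^{k-d/s'}\lesssim L^{-\beta},\qquad\beta:=d/s'-k>0. \]
Thus \eqref{abn} holds for $\nu$ close to $1$, and Proposition~\ref{pro:end} gives Theorem~\ref{thm1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $s'=2^{k-1}$, so that $\kappa s'=(12kR)^{k-1}$. Condition \eqref{dim} implies that $s>p_c$ and
\begin{equation}\label{Blarge}
B>3K(R+2)\kappa s'.
\end{equation}
When $N<N_0$, we have $A_Nf\lesssim Mf$. Separating the term $\theta=0$ in \eqref{cong}, we therefore obtain \eqref{highlow} with $\alpha=K-R$ and
\[ E_Lf:=L^{K-R}\sup_{N\ge\max(L,N_0)}\ \sum_{0\ne\theta\in\Theta(N,L)}|T_{N,\theta}f|. \]

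Fix $H,u,b$. For each $N$, consider the nonzero $\theta\in\Theta(N,L)$ that have height at least $H$ and equal $\theta_N(u,b,\tau)$ for some $|\tau|<2H/u$. Since $q_j\le N^j$, there are at most $(6H/u)^R$ of them. By Proposition~\ref{pro:minor}(b) and \eqref{crude}, each satisfies
\[ \|T_{N,\theta}\|_{s\to s}\lesssim\max(H,L^\kappa)^{-B/(\kappa s')}. \]
List these points in any order for each $N$, and apply Proposition~\ref{pro:major} once for each position in the list. Summing over the positions, and then over $b$, $u$ and $H$, we find by \eqref{Blarge} that
\[ \|E_L\|_{s\to s,\infty}\lesssim L^{K-R}\sum_HH^{R+1}\max(H,L^\kappa)^{1-B/(\kappa s')}\lesssim L^{-\beta}, \]
where $\beta:=B/s'-K+R-(R+2)\kappa$.

Take $\nu=1-1/(3K)$. Then $\alpha<\nu K$, and by \eqref{dim},
\[ \beta-\nu\Big(\frac d{s'}-K\Big)=\frac1{s'}\Big(\frac d{3K}-\sigma-(R+2)\kappa s'\Big)+R-\frac13>0. \]
The theorem now follows from Proposition~\ref{pro:end}.
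\end{proof}

\section{Minor Arc Analysis}\label{sec3}

We first prove two counting lemmas, and use them to establish a form of Weyl's inequality for operators. Each part of Proposition~\ref{pro:minor} is then an application of that inequality. In the three lemmas, $N$ is any real number at least $1$, and $d$ and $B$ are free parameters.

If $\phi$ is a polynomial in $d$ variables of degree at most $j$, we write
\[ \D\phi(z_1,\dots,z_{j-1}):=\partial_{z_1}\cdots\partial_{z_{j-1}}\nabla\phi, \]
where $\partial_z$ is the derivative in the direction $z$. This vector depends linearly on each $z_i$, through a symmetric matrix. We write the arguments as $(h,\mathbf x)$, with $\mathbf x=(x_1,\dots,x_{j-2})$ a tuple of vectors.

\subsection{Two counting lemmas}

\begin{lemma}\label{lem:shrink}
If $S$ is a real symmetric $d\times d$ matrix, $N\ge2$, $1\le X\le N$ and $0<\eta\le1/N$, then
\[ N^{-d}\sum_{|x|\le4N}\big(1+\|Sx\|/\eta\big)^{-2d}\lesssim X^{-d}\,\#\big\{x\in\Z^d:|x|<X,\ \|Sx\|<\eta X/N\big\}. \]
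The implied constant depends only on $d$.
\end{lemma}

\begin{proof}
Let $n(Y,\eps)$ be the number of $x\in\Z^d$ with $|x|<Y$ and $\|Sx\|<\eps$. Partition $[-4N,4N]^d$ into $O(1)$ boxes of side less than $N$, and partition $\T^d$ into equal boxes with side in $[\eta/2,\eta)$. By taking differences, we see that at most $n(N,\eta)$ points $x$ of a box of the first kind have $Sx$ in a given box of the second kind. The sum over $x$ is therefore $O(n(N,\eta))$.

Davenport's shrinking lemma \cite[Lemma 12.6]{Davenport} states that
\[ n(aZ_2,Z_2/a)\lesssim(Z_2/Z_1)^d\,n(aZ_1,Z_1/a)\qquad(a>1,\ 0<Z_1\le Z_2\le1). \]
We apply it with $a=(N/\eta)^{1/2}$, $Z_2=(N\eta)^{1/2}$ and $Z_1=Z_2X/N$.
\end{proof}

In the next two lemmas, $1\le P\le L$. The field $\mathbb K$ is either $\mathbb C$ or the algebraic closure of $\mathbb F_q$ for a prime $q>j$ with $q\ge L/2$. Finally, $G$ is an integral form of degree $j$ such that $\{\nabla G=0\}$ has codimension at least $B$ in $\mathbb K^d$.

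\begin{lemma}\label{lem:rank}
Let $j\ge3$. Let $\mathcal X_\rho$ be the set of integer tuples $\mathbf x$ with $|\mathbf x|<P$ for which the map $h\mapsto\D G(h,\mathbf x)$ has rank $\rho$ over $\mathbb K$. Then
\[ \#\mathcal X_\rho\lesssim P^{(j-2)d-(B-\rho)_+}, \]
with a constant depending only on $d$ and $j$.
\end{lemma}

\begin{proof}
We use Birch's diagonal argument. The variety $Z=\{\D G=0\}\subset\mathbb K^{(j-1)d}$ is a cone, and $\D G(x,\dots,x)=(j-1)!\,\nabla G(x)$. Thus $Z$ meets the diagonal, a subspace of codimension $(j-2)d$, in dimension at most $d-B$. It follows that $\dim Z\le(j-1)d-B$.

Let $Y$ be the variety of those $\mathbf x$ for which the rank is at most $\rho$. The fibres of $Z$ over $Y$ have dimension at least $d-\rho$. Hence $\dim Y\le(j-2)d-(B-\rho)_+$.

A variety of dimension $m$, defined by equations of bounded degree, has $O((\#I)^m)$ points with all coordinates in a finite set $I\subset\mathbb K$. This follows from B\'ezout's theorem by induction on $m$, on slicing each component along a coordinate that is not constant on it. The lemma follows, because the integers of size less than $P$ map $O(1)$-to-one into $\mathbb K$.
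\end{proof}

\subsection{Weyl's inequality for operators}

\begin{lemma}\label{lem:weyl}
Let $j\ge2$, $c\ge1$, $s'=c2^{j-1}$ and $1\le P\le L\le\min(N,P^c)$. Let $\phi$ be a real polynomial of degree at most $j$. Suppose that $\D G(h,\mathbf x)=0$ in $\mathbb K^d$ for every integer solution of
\begin{equation}\label{system}
|h|<L,\qquad|\mathbf x|<P,\qquad\|\D\phi(h,\mathbf x)\|<LP^{j-2}N^{-j}.
\end{equation}
Let $v$ be smooth and supported in $[-2,2]^d$, and let $T$ be convolution with $N^{-d}v(y/N)e(\phi(y))$. Then
\[ \|T\|_{s\to s}\lesssim L^{-B/s'}. \]
The constant depends only on $d,j,c$ and on bounds for $v$ and finitely many of its derivatives.
\end{lemma}

\begin{proof}
We may assume that $N\ge2$. Put $g(y)=v(y/N)e(\phi(y))$ and
\[ \mathcal C(h):=N^{-d}\sum_yg(y+h)\overline{g(y)}. \]
This vanishes for $|h|>4N$, and $T^*T$ is convolution with $N^{-d}\mathcal C$. By the inequalities of H\"older and Young,
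\[ \|Tf\|_2^2\le\|T^*Tf\|_{s'}\|f\|_s\le N^{-d}\|\mathcal C\|_{s'/2}\|f\|_s^2. \]
If $f$ is supported in a cube of side $N$, then $Tf$ is supported in the concentric cube of side $5N$, and so $\|Tf\|_s\lesssim N^{d/s-d/2}\|Tf\|_2$. We split a general $f$ into such pieces. Since the larger cubes have bounded overlap, we obtain
\begin{equation}\label{TT}
\|T\|_{s\to s}^{s'}\lesssim N^{-d}\sum_{|h|\le4N}|\mathcal C(h)|^{c2^{j-2}}.
\end{equation}
It remains to show that the right side is $O(L^{-B})$.

Apply Weyl differencing $j-2$ times to $\mathcal C(h)$. The resulting sum over $y$ has the phase $y\cdot\D\phi(h,\mathbf x)$, up to a constant. Its amplitude is a product of translates of $v(y/N)$ and its conjugate. Repeated summation by parts therefore gives
\begin{equation}\label{diff}
|\mathcal C(h)|^{2^{j-2}}\lesssim N^{-(j-2)d}\sum_{|\mathbf x|\le4N}\big(1+N\|\D\phi(h,\mathbf x)\|\big)^{-2d}.
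\end{equation}

Suppose first that $j=2$, so that $\mathbf x$ is absent. Since $|\mathcal C|^c\lesssim|\mathcal C|$, Lemma~\ref{lem:shrink} bounds the right side of \eqref{TT} by $O(L^{-d})$ times the number of solutions of \eqref{system}. These solutions lie in a subspace of $\mathbb K^d$ of dimension at most $d-B$. There are thus $O(L^{d-B})$ of them, as required.

Now let $j\ge3$. We apply Lemma~\ref{lem:shrink} with $X=P$ to the variables $x_1,\dots,x_{j-2}$ in \eqref{diff}, one after another. Each step multiplies the tolerance by $P/N$. With $\eta=P^{j-2}N^{1-j}$, we obtain
\[ |\mathcal C(h)|^{2^{j-2}}\lesssim\sum_{\rho=0}^d\mu_\rho(h),\qquad\mu_\rho(h):=P^{-(j-2)d}\,\#\{\mathbf x\in\mathcal X_\rho:\|\D\phi(h,\mathbf x)\|<\eta\}. \]
By Lemma~\ref{lem:rank},
\begin{equation}\label{musup}
\sup_h\mu_\rho(h)\lesssim P^{-(B-\rho)_+}.
\end{equation}
Next, fix $\mathbf x\in\mathcal X_\rho$. The solutions $h$ of \eqref{system} lie in a subspace of $\mathbb K^d$ of dimension $d-\rho$, so there are $O(L^{d-\rho})$ of them. Lemma~\ref{lem:shrink} with $X=L$ gives
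\[ N^{-d}\,\#\{|h|\le4N:\|\D\phi(h,\mathbf x)\|<\eta\}\lesssim L^{-\rho}. \]
Summing over $\mathbf x\in\mathcal X_\rho$, we get
\begin{equation}\label{mumean}
N^{-d}\sum_{|h|\le4N}\mu_\rho(h)\lesssim P^{-(B-\rho)_+}L^{-\rho}.
\end{equation}
Since $P^c\ge L$, the bounds \eqref{musup} and \eqref{mumean} yield
\[ N^{-d}\sum_{|h|\le4N}\mu_\rho(h)^c\lesssim P^{-c(B-\rho)_+}L^{-\rho}\le L^{-B} \]
for every $\rho$. This completes the proof.
\end{proof}

The Fourier multiplier of a convolution operator is bounded by its $\ell^s$ operator norm. Under the hypotheses of the lemma, we therefore also have
\begin{equation}\label{scalar}
\sum_yv(y/N)e(\phi(y))\lesssim N^dL^{-B/s'}.
\end{equation}

\subsection{Proof of Proposition \ref{pro:minor}}

(a) Choose $C_0\ge1$ so that $|\D F(z_1,\dots,z_{k-1})|\le C_0|z_1|\cdots|z_{k-1}|$, and put
\[ L=\min\big\{N,(H_N(\theta)/(2C_0))^\gamma\big\},\qquad P=L^{1/c}. \]
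If $L<1$, the claim is trivial. Otherwise, we apply Lemma~\ref{lem:weyl} with $\phi=\theta F$, $G=F$ and $\mathbb K=\mathbb C$. To check its hypothesis, suppose that at a solution of \eqref{system} some coordinate of $\D F(h,\mathbf x)$ has absolute value $u\neq0$. Then
\[ \max\{u,N^k\|u\theta\|\}\le C_0LP^{k-2}=C_0L^{1/\gamma}<H_N(\theta), \]
which is impossible.

\medskip
(b) Write $\theta_i=a_i/q_{k_i}$ with $0\le a_i<q_{k_i}$, and let $j$ be the largest $k_i$ for which $a_i\ne0$. The polynomial $\phi=\theta\cdot\F$ has degree at most $j$, and
\[ \D\phi=q_j^{-1}\D G,\qquad G:=\sum_{k_i=j}a_iF_i. \]
Let $\mathbb K$ be the algebraic closure of $\mathbb F_{q_j}$. At any zero of $\nabla G$ in $\mathbb K^d$, the Jacobian matrix of $\F$ has rank less than $R$. In all but finitely many characteristics, the locus where this happens has dimension at most $\sigma$. Since $q_j\ge N/2$, the assumptions on $G$ and $\mathbb K$ hold when $N_0$ is large.

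Take $P=L$ and $c=2^{k-j}$. At a solution of \eqref{system}, we have
\[ \|\D G(h,\mathbf x)/q_j\|<L^{j-1}N^{-j}\le1/q_j. \]
Hence $\D G(h,\mathbf x)\equiv0\pmod{q_j}$, and Lemma~\ref{lem:weyl} applies.

\medskip
(c) We select one degree at which to difference (compare Browning and Heath-Brown \cite{BHB}). We then use a dichotomy due to Dietmann \cite{Dietmann} and Schindler \cite{Schindler}. We may assume that $l=d$, that $|a|\le2N$, and that $H_N(\theta)$ is large.

For $2\le j\le k+1$, put
\[ H^{(j)}:=\min_{u\in\mathbb N}\max\big(\{u\}\cup\{N^{k_i}\|u\theta_i\|:k_i\ge j\}\big). \]
Then $H^{(2)}=H_N(\theta)$, $H^{(k+1)}=1$, and $H^{(j)}\le N^k$. Let $C=3kR$, and let $j\in[2,k]$ be the largest index with $H^{(j)}\ge H_N(\theta)^{C^{2-j}}$. Put $U=H_N(\theta)^{C^{1-j}}$ and $n=N/U$. Then
\begin{equation}\label{gap}
H^{(j+1)}\le U,\qquad U^C\le H^{(j)}\le N^k.
\end{equation}
In particular $U\le n$, and the set $I=\{i:k_i=j\}$ is not empty. Choose $u\le U$ so that
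\[ \theta_i=b_i/u+\beta_i,\qquad b_i\in\Z,\qquad|\beta_i|\le(U/u)N^{-k_i}\qquad\text{whenever }k_i>j. \]

Split the first $d-1$ variables into residue classes modulo $u$, and insert a smooth partition of unity at scale $un\le N$. This writes our sum as $O((N/n)^{d-1})$ sums over points
\[ y=y_0+u(z,0),\qquad z\in\Z^{d-1},\quad|z|\le2n, \]
where $|y_0|\lesssim N$. Consider one of these sums and an index $i$ with $k_i>j$. The factor $e(b_iF_i(y)/u)$ is constant. The derivatives of order $m\ge1$ of $\beta_iF_i(y)$ with respect to $z/n$ are $O((U/u)(un/N)^m)=O(1)$. The sum therefore has the form
\[ \sum_zv(z/n)e(\phi(z)),\qquad\phi(z)=\sum_{k_i\le j}\theta_iF_i(y)+\xi\cdot y, \]
where $v$ is supported in $[-2,2]^{d-1}$ and has bounded derivatives of each order. Writing $G^\flat(z)=G(z,0)$ for any form $G$, we have $\D\phi=u^j\sum_{i\in I}\theta_i\D F_i^\flat$.

Now consider all integer tuples with
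\begin{equation}\label{system2}
|h|<U,\qquad|\mathbf x|<U,\qquad\|\D\phi(h,\mathbf x)\|<U^{j-1}n^{-j}=U^{2j-1}N^{-j}.
\end{equation}
Each such tuple and each coordinate $m\le d-1$ give a vector $(\D F_i^\flat(h,\mathbf x)_m)_{i\in I}\in\Z^I$. We claim that these vectors do not span $\mathbb Q^I$.

If they did, some of them would form the rows of a nonsingular matrix $V$, with entries $O(U^{j-1})$, such that $\|u^jV(\theta_i)_{i\in I}\|<U^{2j-1}N^{-j}$. Put $u_1=u^j|\det V|$ and $E=j+(j-1)R$. Then $u_1\lesssim U^E$. Multiplying by the adjugate of $V$, we find that $\|u_1\theta_i\|\lesssim U^EN^{-j}$ for $i\in I$. For $k_i>j$, we have
\[ \|u_1\theta_i\|\le(u_1/u)\,UN^{-k_i}\lesssim U^EN^{-k_i}. \]
Thus $H^{(j)}\lesssim U^E$. Since $E<C$ and $U$ is large, this contradicts \eqref{gap}.

Hence there is a nontrivial integer combination $G=\sum_{i\in I}a_iF_i$ such that $\D G^\flat$ vanishes at every solution of \eqref{system2}. The cone $\{\nabla G^\flat=0\}\subset\mathbb C^{d-1}$ has dimension at most $\sigma+1$, because the single further equation $\partial_dG(z,0)=0$ places $(z,0)$ in $V^*$. Its codimension is therefore at least $B-2\ge B/2$. We apply \eqref{scalar} in $d-1$ variables at scale $n$, with $P=L=U$ and $c=1$. This gives
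\[ \sum_zv(z/n)e(\phi(z))\lesssim n^{d-1}U^{-B/2^j}\le n^{d-1}H_N(\theta)^{-B/(2\kappa)}, \]
since $\kappa=(2C)^{k-1}$. Adding up the $O((N/n)^{d-1})$ sums proves (c). \qed

\section{Major Arc Analysis}\label{sec4}

We prove Proposition~\ref{pro:major} by separating an arithmetic factor from an Archimedean one, as in \cite{MSW}. We do not estimate either factor alone, since only the product of their norms matters. The Archimedean factor is handled by the following lemma, which is in the spirit of results of Carbery \cite{Carbery} and Seeger \cite{Seeger}.

\begin{lemma}\label{lem:CZ}
Let $1<s\le2$, $H\ge1$ and $0<\delta\le1$. Let $n\ge1$ run over a subset of a geometric progression of ratio $2$. For each $n$, let $\psi_n$ be supported in $[-2,2]^d$, with $|\psi_n|\lesssim1$ and $|\nabla\psi_n|\lesssim H$. Let $\Psi_n$ be convolution on $\Z^d$ with $n^{-d}\psi_n(\cdot/n)$, and suppose that $\|\Psi_n\|_{s\to s}\lesssim\delta$. Then $\Psi_*:=\sup_n|\Psi_n|$ satisfies
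\[ \|\Psi_*\|_{s\to s,\infty}\lesssim\delta\mathcal L,\qquad\mathcal L:=\log(2H/\delta). \]
\end{lemma}

\begin{proof}
Let $m_n$ be the multiplier of $\Psi_n$, and let $a_n$ be that of the average over $\{|z|\le n\}$. We have $|m_n|\lesssim\delta$. The mean value theorem and summation by parts then give
\[ |m_n(\xi)-m_n(0)a_n(\xi)|\lesssim\min\big\{\delta,\ n\|\xi\|,\ H/(n\|\xi\|)\big\}. \]
The squares of these bounds have sum $O(\delta^2\mathcal L)$ over $n$. Plancherel's theorem and the boundedness of $M$ therefore yield
\begin{equation}\label{L2}
\|\Psi_*\|_{2\to2}\lesssim\delta\mathcal L.
\end{equation}

By homogeneity, it suffices to show that $\Psi_*g\lesssim\delta\mathcal L$ outside a set of size $O(\|g\|_s^s)$. Consider the maximal dyadic cubes $Q$ on which the average of $|g|^s$ exceeds $1$. They satisfy $\sum\#Q\le\|g\|_s^s$ and give a Calder\'on--Zygmund decomposition $g=g_0+\sum_Qb_Q$. Here $|g_0|\lesssim1$ and $\|g_0\|_s\le\|g\|_s$. Each $b_Q$ is supported on $Q$, has sum zero, and satisfies $\|b_Q\|_s^s\lesssim\#Q$.

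By \eqref{L2}, the set where $\Psi_*g_0>\delta\mathcal L$ has size $O(\|g_0\|_2^2)=O(\|g\|_s^s)$. For each $n$, we divide the cubes into three classes according to their side $2^i$.

If $2^i>n$, then $\Psi_nb_Q$ is supported in $5Q$. The union of all the cubes $5Q$ has size $O(\|g\|_s^s)$.

If $2^i\le n\delta/H$, the cancellation of $b_Q$ gives $|\Psi_nb_Q|\lesssim\delta n^{-d}\#Q$. At a given point, only cubes within distance $O(n)$ contribute. As the cubes are disjoint, their total contribution is $O(\delta)$.

The remaining cubes have $i=\lfloor\log_2n\rfloor-r$ with $0\le r\lesssim\mathcal L$. Let $b_i$ be the sum of the $b_Q$ over the cubes of side $2^i$. For each fixed $r$,
\[ \Big\|\sup_n|\Psi_nb_{\lfloor\log_2n\rfloor-r}|\Big\|_s^s\lesssim\delta^s\sum_i\|b_i\|_s^s\lesssim\delta^s\|g\|_s^s. \]
We sum the norms over $r$ and apply Chebyshev's inequality.
\end{proof}

\subsection*{Proof of Proposition \ref{pro:major}}

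Write $T_N=T_{N,\theta_N(\omega_N)}$. There are $O(\log(2H/\delta))$ scales $N<2H^2/\delta$, and we treat them by the triangle inequality. So assume that $N\ge2H^2/\delta$. The kernel of $T_N$ is
\begin{equation}\label{kernel}
N^{-d}\chi(y)\psi_N(y/N),\qquad\chi(y)=e(b\cdot\F(y)/u),\qquad\psi_N(y)=w(y)e(\tau_N\cdot\F(y)).
\end{equation}
Here $\chi$ is periodic modulo $u$, and $|\nabla\psi_N|\lesssim H$.

Write $x=uz+t$ with $t\in\{0,\dots,u-1\}^d$. This identifies $\Z^d$, as a set, with $\Z^d\times(\Z/u\Z)^d$. Let $S$ be convolution with $u^{-d}\chi$ on $(\Z/u\Z)^d$. With $n=N/u$, let $\Psi_n$ be convolution with $n^{-d}\psi_N(\cdot/n)$ on $\Z^d$. If $x'=uz'+t'$, then $(x-x')/N$ differs from $(z-z')/n$ by at most $u/N$. Since $uH/N\le\delta$, it follows that
\begin{equation}\label{tensor}
|T_Nf(x)-(\Psi_n\otimes S)f(x)|\lesssim\delta N^{-d}\sum_{|y|\le3N}|f(x-y)|.
\end{equation}
In particular, $\|\Psi_n\otimes S\|_{s\to s}\lesssim\delta$. Testing on product functions, we deduce that
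\[ \|\Psi_n\|_{s\to s}\|S\|_{s\to s}\lesssim\delta. \]

Since $0<\|S\|_{s\to s}\le1$, Lemma~\ref{lem:CZ} applies with $\delta$ replaced by $\delta_1=\min(1,\delta/\|S\|_{s\to s})\ge\delta$. We use it on the function $z\mapsto(\mathrm{Id}\otimes S)f(z,t)$ for each $t$, and add the sizes of the level sets. This gives
\[ \Big\|\sup_n|\Psi_n\otimes S|\Big\|_{s\to s,\infty}\lesssim\delta_1\log(2H/\delta_1)\|S\|_{s\to s}\le\delta\log(2H/\delta). \]
Finally, the error in \eqref{tensor} is $O(\delta Mf)$, uniformly in $N$. \qed

\section{Endpoint Contribution}\label{sec5}

This section contains the proof of Proposition~\ref{pro:end}. Write $p=p_c$, and note that
\begin{equation}\label{ident}
(d-K)(p-1)=K,\qquad(d-K)(s-p)=s(d/s'-K).
\end{equation}
By homogeneity, it suffices to show for $f\ge0$ that $A_*f\lesssim1$ outside a set of size $O(\|f\|_p^p)$. Put
\[ f_0=f\mathbf 1_{\{f\le1\}},\qquad f_m=f\mathbf 1_{\{2^{m-1}<f\le2^m\}}\quad(m\ge1), \]
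and define $L_m$ by $L_m^{\nu(d-K)}=2^m$ for $m\ge0$. At scale $N$, we separate the large values
\[ g_N:=\sum_{m:\,L_m>N}f_m \]
from the rest of $f$.

\emph{The small values.} By \eqref{highlow},
\[ \sup_NA_N(f-g_N)\lesssim\sum_{m\ge0}\big(L_m^\alpha Mf_m+E_{L_m}f_m\big). \]
We have $Mf_0\le1$. Put $\eps_m=(m+1)^{-2}$. For $m\ge1$, the weak $(1,1)$ inequality for $M$ and \eqref{ident} give
\[ \#\{L_m^\alpha Mf_m>\eps_m\}\lesssim\eps_m^{-1}L_m^\alpha2^{-m(p-1)}\|f_m\|_p^p=\eps_m^{-1}L_m^{\alpha-\nu K}\|f_m\|_p^p. \]
Similarly, for $m\ge0$,
\[ \#\{E_{L_m}f_m>\eps_m\}\lesssim\eps_m^{-s}L_m^{-\beta s}2^{m(s-p)}\|f_m\|_p^p=\eps_m^{-s}L_m^{s(\nu(d/s'-K)-\beta)}\|f_m\|_p^p. \]
By \eqref{abn}, both exponents of $L_m$ are negative. The union of all these sets therefore has size $O(\|f\|_p^p)$. Outside it, $\sup_NA_N(f-g_N)\lesssim1$.

\emph{The large values.} Let $\Omega$ be the set of $x$ such that $\sum_{|y-x|\le2N}f(y)^p>N^d$ for some $N$. The weak $(1,1)$ inequality gives $\#\Omega\lesssim\|f\|_p^p$.

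Fix $N$, and tile $\Z^d$ by cubes of side $N$. Let $Q$ be one of them that is not contained in $\Omega$, and let $Q^*$ be the set of points within distance $N$ of $Q$. Then
\[ m_Q:=N^{-d}\sum_{y\in Q^*}f(y)^p\le1. \]
Put $t=N^{K-d}g_N$. We have $\sum_{Q^*}t^p\le m_Q$, so $t\le1$ on $Q^*$. The nonzero values of $t$ exceed $\frac12N^{-(1-\nu)(d-K)}$. Hence, by \eqref{ident},
\begin{equation}\label{mass}
\sum_{y\in Q^*}t(y)\lesssim N^{(1-\nu)K}m_Q.
\end{equation}

Suppose that $x\in Q$ and $A_Ng_N(x)>2$. For some $\lambda$, the sum $\Sigma$ of $t(y)$ over the points $y\in Q^*$ with $\F(x-y)=\lambda$ then exceeds $2$. Since $t\le1$, we obtain
\[ \sum_{\substack{y,y'\in Q^*\\ y\ne y'}}t(y)t(y')\,\mathbf 1_{\{\F(x-y)=\F(x-y')\}}\ge\Sigma^2-\Sigma>2. \]
Because $\F$ has no period, for $y\ne y'$ some $F_i(x-y)-F_i(x-y')$ is a nonzero polynomial in $x$. It has $O(N^{d-1})$ zeros in $Q$. Summing over $x$ and using \eqref{mass}, we find that
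\[ \#\{x\in Q:A_Ng_N(x)>2\}\lesssim N^{d-1+2(1-\nu)K}m_Q^2\le N^{2(1-\nu)K-1}\sum_{y\in Q^*}f(y)^p. \]
The sets $Q^*$ have bounded overlap, and $2(1-\nu)K<1$ by \eqref{abn}. We may therefore sum over $Q$ and $N$, and conclude that
\[ \#\Big\{x\notin\Omega:\sup_NA_Ng_N(x)>2\Big\}\lesssim\|f\|_p^p. \]
This completes the proof. \qed

\section{Prime Points}\label{sec6}

We now prove Theorem~\ref{thm4}. If $f$ is the unit mass at the origin, then $W_*f\gtrsim N^{K-d}(\log N)^d$ on $\mathbb P^d\cap[N/2,N]^d$. This set has size $\gtrsim(N/\log N)^d$. Hence $W_*f\notin\ell^{p_c,\infty}$, which proves the negative assertions.

For the positive assertion, it suffices to treat $p_c<p<2$, by the argument at the start of Section~\ref{sec2}. Fix $p_1\in(p_c,p)$ and an integer $t\ge2$ with $p_1/t'>p_c$. Below, $\eps>0$ is arbitrarily small and may change from line to line. We record that \eqref{Blarge} implies
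\begin{equation}\label{B8}
B/(8\kappa)\ge\max(K+2,R+2).
\end{equation}

\subsection{Weighted averages and the sieve}

For a function $\varrho$ on $\Z^d$, define
\[ A_N[\varrho]f(x):=N^{K-d}\sup_\lambda\Big|\sum_{\F(y)=\lambda}w(y/N)\varrho(y)f(x-y)\Big|. \]

\begin{lemma}\label{lem:holder}
If $\varrho_0\ge0$ and $|\varrho(y)|\le\varrho_0(y_1)+\dots+\varrho_0(y_d)$, then
\[ A_N[\varrho]f\lesssim\Big(\frac1N\sum_{|n|\le2N}\varrho_0(n)^t\Big)^{1/t}\big(A_*|f|^{t'}\big)^{1/t'}. \]
\end{lemma}

\begin{proof}
By orthogonality, Proposition~\ref{pro:minor}(c), \eqref{param} and \eqref{B8},
\[ \sum_{\F(y)=\lambda,\ y_l=n}w(y/N)\lesssim N^{d-1-K}\sum_HH^{R+1-B/(2\kappa)}\lesssim N^{d-1-K}, \]
uniformly in $\lambda$, $l$ and $n$. The lemma follows from H\"older's inequality.
\end{proof}

By Theorem~\ref{thm2}, the operator $f\mapsto(A_*|f|^{t'})^{1/t'}$ is bounded on $\ell^{p_1}$ and on $\ell^p$.

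We majorize the primes by Selberg's sieve, expanded in Ramanujan sums $c_m$ as in Ramar\'e \cite{Ramare} and Green and Tao \cite{GT}. Let $\mu$ and $\varphi$ be the functions of M\"obius and Euler. With $D=N^{1/(16td)}$, put
\[ \Lambda_N(n):=\frac1J\Big(\sum_{r\le D}\frac{\mu(r)}{\varphi(r)}c_r(n)\Big)^2,\qquad J:=\sum_{r\le D}\frac{\mu(r)^2}{\varphi(r)}\ge\log D. \]
Then $\Lambda_N\ge0$, and $\Lambda_N(n)=J\gtrsim\log N$ for every prime $n>D$. Moreover,
\begin{equation}\label{sieve}
\Lambda_N=\sum_{m\le D^2}a_{N,m}c_m,\qquad a_{N,m}\lesssim m^{\eps-1}.
\end{equation}
To see this, expand the square, using multiplicativity and the identity $c_q^2=(q-1)+(q-2)c_q$ for primes $q$. The terms involving $c_m$ come from squarefree pairs $r=g_1g_2r_1$, $r'=g_1g_2r_2$ with $(r_1,r_2)=1$ and $m=g_1r_1r_2$. Each has a coefficient of size at most $1/(J\varphi(m)\varphi(g_2))$. The sum over $g_2$ cancels the factor $1/J$, and $m$ has $O(m^\eps)$ such factorizations.

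The points $y$ with some coordinate at most $D$ contribute $O((A_*|f|^{t'})^{1/t'})$ to $W_*f$. This follows from Lemma~\ref{lem:holder} with $\varrho_0=(\log N)^d\mathbf 1_{[1,D]}$. For $f\ge0$, the other points contribute $O(\sup_NA_N[\Lambda_N^{\otimes d}]f)$.

For a vector $\mathbf Q=(Q_1,\dots,Q_d)$ of dyadic numbers, put $Q=\max_lQ_l$ and $\Pi=Q_1\cdots Q_d$. Define
\[ \varrho_{N,\mathbf Q}(y):=\prod_{l=1}^d\sum_{Q_l\le m<2Q_l}a_{N,m}c_m(y_l),\qquad W^{\mathbf Q}:=\sup_{N\ge Q^{8td}}A_N[\varrho_{N,\mathbf Q}], \]
where $a_{N,m}=0$ for $m>D^2$. By \eqref{sieve}, $\sup_NA_N[\Lambda_N^{\otimes d}]f\le\sum_{\mathbf Q}W^{\mathbf Q}f$. We shall prove that
\begin{equation}\label{two}
\|W^{\mathbf Q}\|_{p_1\to p_1}\lesssim\Pi^\eps,\qquad\|W^{\mathbf Q}\|_{2\to2,\infty}\lesssim\Pi^{\eps-1/8}.
\end{equation}
Marcinkiewicz interpolation then bounds $\|W^{\mathbf Q}\|_{p\to p}$ by a negative power of $\Pi$. This is summable over $\mathbf Q$, and Theorem~\ref{thm4} follows.

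\subsection{Proof of (\ref{two})}

Let $\vartheta(n)$ be the number of positive divisors of $n$ that are less than $2Q$. From \eqref{sieve} and the inequality
\begin{equation}\label{ram}
|c_m(n)|\le\sum_{r\mid m,\ r\mid n}r,
\end{equation}
we get $|\varrho_{N,\mathbf Q}(y)|\lesssim\Pi^\eps\prod_l\vartheta(y_l)\le\Pi^\eps\sum_l\vartheta(y_l)^d$. Also, for $N\ge Q^{8td}$,
\[ \frac1N\sum_{|n|\le2N}\vartheta(n)^{td}\lesssim\sum_{r_1,\dots,r_{td}<2Q}\Big(\frac1{\operatorname{lcm}(r_1,\dots,r_{td})}+\frac1N\Big)\lesssim Q^\eps. \]
The first bound in \eqref{two} now follows from Lemma~\ref{lem:holder}.

For the second, let $\mathbf m$ run over the $\Pi$ vectors with $Q_l\le m_l<2Q_l$. Let $T^{\mathbf m}_{N,\theta}$ be the operator whose kernel is that of $T_{N,\theta}$ multiplied by $\prod_lc_{m_l}(y_l)$. Orthogonality and \eqref{sieve} give
\begin{equation}\label{primecircle}
A_N[\varrho_{N,\mathbf Q}]f\lesssim\Pi^{\eps-1}N^K\int_{\T^R}\sum_{\mathbf m}|T_{N,\theta}^{\mathbf m}f|\,d\theta.
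\end{equation}
Each $T^{\mathbf m}_{N,\theta}$ is a sum of $O(\Pi)$ conjugates of $T_{N,\theta}$ by modulations that do not depend on $N$. By \eqref{crude} and \eqref{B8}, the part of \eqref{primecircle} with $H_N(\theta)>N^{1/4}$ therefore has $\ell^2$ operator norm $O(\Pi^{1+\eps}N^{-2})$. The sum of these norms over $N\ge Q^{8td}\ge\Pi$ is $O(\Pi^{\eps-1})$.

By \eqref{param}, the other part of \eqref{primecircle} is at most $\sum_H\int_{\mathcal P_H}S_{H,\omega}f\,d\omega$, where
\[ S_{H,\omega}f:=\Pi^{\eps-1}\sum_{\mathbf m}\sup_N|T^{\mathbf m}_{N,\theta_N(\omega)}f|. \]
Here the supremum is over those $N\ge\max(H^4,Q^{8td})$ for which $H_N(\theta_N(\omega))\ge H$. Proposition~\ref{pro:major} and \eqref{crude}, applied to each conjugate, give
\begin{equation}\label{S1}
\|S_{H,\omega}\|_{2\to2,\infty}\lesssim\Pi^{1+\eps}H^{\eps-B/(2\kappa)}.
\end{equation}
We claim that also
\begin{equation}\label{S2}
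\|S_{H,\omega}\|_{2\to2}\lesssim\Pi^{\eps-1/2}H^\eps.
\end{equation}
The geometric mean of \eqref{S1} and \eqref{S2}, with weights $\frac14$ and $\frac34$, is $\Pi^{\eps-1/8}H^{\eps-B/(8\kappa)}$. By \eqref{B8}, this can be integrated over $\mathcal P_H$ and summed over $H$. It therefore remains only to prove \eqref{S2}.

Write $\omega=(u,b,\tau)$. Let $X_{\mathbf m}$ be the set of $\xi\in\T^d$ for which there are integers $a_l$, coprime to $m_l$, with
\[ \|u(\xi_l-a_l/m_l)\|<1/(8Q^2)\qquad(1\le l\le d). \]
Let $f_{\mathbf m}$ be the Fourier projection of $f$ to $X_{\mathbf m}$. Distinct fractions with denominators below $2Q$ are more than $1/(4Q^2)$ apart. Hence $\xi$ determines each $ua_l/m_l$ modulo $1$, and so it determines $m_l/(m_l,u)$. By the divisor bound, each $\xi$ lies in $O(H^\eps)$ of the sets $X_{\mathbf m}$. Thus
\begin{equation}\label{orth}
\sum_{\mathbf m}\|f_{\mathbf m}\|_2\le\Pi^{1/2}\Big(\sum_{\mathbf m}\|f_{\mathbf m}\|_2^2\Big)^{1/2}\lesssim\Pi^{1/2}H^\eps\|f\|_2.
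\end{equation}
By \eqref{ram},
\[ |T^{\mathbf m}_{N,\theta}f_{\mathbf m}(x)|\lesssim\sum_{r_1\mid m_1}\cdots\sum_{r_d\mid m_d}\frac{r_1\cdots r_d}{N^d}\sum_{\substack{|y|\le2N\\ r_l\mid y_l\ (1\le l\le d)}}|f_{\mathbf m}(x-y)|. \]
Since $r_l\le N$, each of these $O(\Pi^\eps)$ averages is dominated by a composition of $d$ one-dimensional Hardy--Littlewood maximal operators along progressions. The supremum over $N$ therefore has $\ell^2$ norm $O(\Pi^\eps\|f_{\mathbf m}\|_2)$. By \eqref{orth}, the functions $f_{\mathbf m}$ make an acceptable contribution to \eqref{S2}.

Finally, consider $f-f_{\mathbf m}$. In the notation of \eqref{kernel}, the multiplier of $T^{\mathbf m}_{N,\theta_N(\omega)}$ at $\xi$ is a sum of $O(\Pi)$ terms
\[ N^{-d}\sum_y\chi(y)\psi_N(y/N)e(\zeta\cdot y),\qquad\zeta_l=a_l/m_l-\xi_l,\quad(a_l,m_l)=1. \]
If $\xi\notin X_{\mathbf m}$, then in each term $\|u\zeta_l\|\ge1/(8Q^2)$ for some $l$. Comparing the sum with its shift by $u$ in the $l$th coordinate, we see that the term is $O(Q^2uH/N)=O(Q^2N^{-1/2})$. Consequently,
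\[ \Big\|\sup_N|T^{\mathbf m}_{N,\theta_N(\omega)}(f-f_{\mathbf m})|\Big\|_2\lesssim\sum_{N\ge Q^{8td}}\Pi Q^2N^{-1/2}\|f\|_2\lesssim\Pi^{-1}\|f\|_2. \]
These terms contribute $O(\Pi^{\eps-1})$ to the norm of $S_{H,\omega}$. This proves \eqref{S2}, and with it Theorem~\ref{thm4}. \qed

\begin{thebibliography}{99}\small

\bibitem{ACHK} T. C. Anderson, B. Cook, K. Hughes, and A. Kumchev, \emph{Improved $\ell^p$-boundedness for integral $k$-spherical maximal functions}, Discrete Anal. 2018, Paper No. 10.

\bibitem{ACHKprime} T. C. Anderson, B. Cook, K. Hughes, and A. Kumchev, \emph{On the ergodic Waring--Goldbach problem}, arXiv:1703.02713.

\bibitem{AKP} T. C. Anderson, A. V. Kumchev, and E. A. Palsson, \emph{Discrete maximal operators over surfaces of higher codimension}, arXiv:2006.09968.

\bibitem{BCSS} A. Bhojak, S. S. Choudhary, S. Samanta, and S. Shrivastava, \emph{Sparse bounds for discrete maximal functions associated with Birch--Magyar averages}, arXiv:2412.06348.

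\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{Bourgain} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. \textbf{19} (2017), 357--394.

\bibitem{Carbery} A. Carbery, \emph{Variants of the Calder\'on--Zygmund theory for $L^p$-spaces}, Rev. Mat. Iberoamericana \textbf{2} (1986), 381--396.

\bibitem{Cook} B. Cook, \emph{Maximal function inequalities and a theorem of Birch}, Israel J. Math. \textbf{231} (2019); arXiv:1711.04298.

\bibitem{CH} B. Cook and K. Hughes, \emph{Bounds for lacunary maximal functions given by Birch--Magyar averages}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:1905.09189.

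\bibitem{Davenport} H. Davenport, \emph{Analytic Methods for Diophantine Equations and Diophantine Inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem{Dietmann} R. Dietmann, \emph{Weyl's inequality and systems of forms}, Q. J. Math. \textbf{66} (2015), 97--110.

\bibitem{GT} B. Green and T. Tao, \emph{Restriction theory of the Selberg sieve, with applications}, J. Th\'eor. Nombres Bordeaux \textbf{18} (2006), 147--182.

\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994), 13--29.

\bibitem{HughesWaring} K. Hughes, \emph{Maximal functions and ergodic averages related to Waring's problem}, Israel J. Math. \textbf{217} (2017), 17--55.

\bibitem{HughesImp} K. Hughes, \emph{$\ell^p$-improving for discrete spherical averages}, Ann. H. Lebesgue \textbf{3} (2020); arXiv:1804.09260.

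\bibitem{Ionescu} A. D. Ionescu, \emph{An endpoint estimate for the discrete spherical maximal function}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1411--1417.

\bibitem{KLM} R. Kesler, M. T. Lacey, and D. Mena, \emph{Sparse bounds for the discrete spherical maximal functions}, Pure Appl. Anal. \textbf{2} (2020), 75--92.

\bibitem{MagyarDyadic} A. Magyar, \emph{$L^p$-bounds for spherical maximal operators on $\Z^n$}, Rev. Mat. Iberoamericana \textbf{13} (1997), 307--317.

\bibitem{Magyar} A. Magyar, \emph{Diophantine equations and ergodic theorems}, Amer. J. Math. \textbf{124} (2002), 921--953.

\bibitem{MSW} A. Magyar, E. M. Stein, and S. Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. (2) \textbf{155} (2002), 189--208.

\bibitem{Ramare} O. Ramar\'e, \emph{On \v Snirel'man's constant}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{22} (1995), 645--706.

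\bibitem{Schindler} D. Schindler, \emph{A variant of Weyl's inequality for systems of forms and applications}, in Advances in the Theory of Numbers, Fields Inst. Commun. \textbf{77}, 2015, 207--218.

\bibitem{Seeger} A. Seeger, \emph{Some inequalities for singular convolution operators in $L^p$-spaces}, Trans. Amer. Math. Soc. \textbf{308} (1988), 259--272.

\bibitem{Tomas} P. A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975), 477--478.

\end{thebibliography}

\end{document}
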